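\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\Gm{{\mathbb G}_m}
\def\DD{{\mathfrak D}}
\def\vol{\mathrm{vol}}
\def\Res{\mathrm{Res}}
\def\Sp{\mathrm{Sp}}
\def\PGL{\mathrm{PGL}}
\def\End{\mathrm{End}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}

\title[Congruent abelian subvarieties]
{Congruent abelian subvarieties and the integral Hodge conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Q$ be a complex abelian fourfold that contains abelian surfaces $A$ and $B$ whose cohomology classes are congruent modulo a prime $p$. Engel, Hotchkiss, Kemboi, Marquand, Perry and Schreieder asked whether the integral Hodge class $([B]-[A])/p$ is algebraic when $A$ and $B$ are very general. We show that the answer is negative. More precisely:
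\begin{itemize}
\item the class is {\sl not} algebraic if $p=2$ and $Q$ is obtained from two very general $(1,2)$-polarized surfaces by a suitable gluing of their $2$-torsion;
\item for every $p$, the class is algebraic if $Q/A$ or $Q/B$ has a polarization of degree prime to $p$.
\end{itemize}
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

This paper deals with a very simple source of integral Hodge classes on a complex abelian variety $Q$. Suppose that $A$ and $B$ are abelian subvarieties of $Q$ whose cohomology classes are congruent modulo a positive integer $n$. Then $([B]-[A])/n$ is an integral Hodge class whose $n$th multiple is algebraic. We will see that the class itself may fail to be algebraic, already for two surfaces in a fourfold.

Let us fix our conventions. All varieties are defined over $\C$, and (co)homology means singular (co)homology. A class in $H^{2k}(Q,\Z)$ is called {\sl algebraic} if it is the class of an algebraic cycle with integer coefficients. A {\sl very general} point of a connected complex manifold is a point outside a suitable countable union of proper closed analytic subsets.

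The following two questions were raised by Engel, Hotchkiss, Kemboi, Marquand, Perry and Schreieder \cite[Sect. 5]{Problems}. Let $Q$ be isogenous to a product of two independently very general polarized abelian surfaces, and let $A,B\subset Q$ be the images of the factors.
\begin{itemize}
\item[({\bf Q1})] Are all integral Hodge classes in $H^4(Q,\Z)$ algebraic?
\item[({\bf Q2})] If $[A]\equiv [B] \bmod p$, is $([B]-[A])/p$ algebraic?
\end{itemize}

Our examples are constructed as follows. Let $g\ge 2$, $d$ and $n$ be positive integers. We write $e_1,\dots,e_{2g}$ for the standard basis of $\Z^{2g}$ and consider the alternating form
$$\psi=d\cdot e_1^*\wedge e_2^*+e_3^*\wedge e_4^*+\dots+e_{2g-1}^*\wedge e_{2g}^*.$$
Let $\DD$ be the Siegel space of those complex structures on $\R^{2g}$ for which $\psi$ is an ample class on the torus $\R^{2g}/\Z^{2g}$. The class of a point on this torus is
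$$\vol=e_1^*\wedge\dots\wedge e_{2g}^*.$$
A pair $(J,J')\in\DD^2$ defines abelian varieties $X$ and $X'$ with polarizations of type $(1,\dots,1,d)$. Let us put
$$\Lambda=\{(u,u')\in\Z^{2g}\oplus\Z^{2g}\mid u\equiv u' \bmod n\},\qquad
Q=(\R^{2g}\oplus\R^{2g})/\Lambda.$$
With the complex structure $J\oplus J'$, the torus $Q$ is an abelian variety isogenous to $X\times X'$. The projections
$$f:Q\to X,\qquad f':Q\to X'$$
have connected kernels $B=\ker f\cong X'$ and $A=\ker f'\cong X$, and $Q$ is obtained by gluing $A$ and $B$ along their $n$-torsion. We have $[B]=f^*\vol$ and $[A]=f'^*\vol$. Since $f$ and $f'$ agree on $\Lambda$ modulo $n$, we get the integral Hodge class
\begin{equation}
\label{gamma}
\gamma=\frac{[B]-[A]}{n}\in H^{2g}(Q,\Z).
\end{equation}

Our main result is the following assertion.

\begin{thm}
\label{main}
Suppose that $d$ and $n$ are even and $(J,J')$ is a very general point of $\DD^2$. Then no odd multiple of $\gamma$ is algebraic.
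\end{thm}

Taking $g=d=n=2$, we obtain a negative answer to ({\bf Q2}), and therefore to ({\bf Q1}).

\begin{rems}
\label{history}
\begin{itemize}
\item[(i)] The integral Hodge conjecture holds for abelian threefolds (Grabowski \cite{Grabowski}) and for one-cycles on products of Jacobians (Beckmann and de Gaay Fortman \cite{BGF}). Engel, de Gaay Fortman and Schreieder \cite{EGFS} proved that it fails for very general principally polarized abelian varieties of dimension at least $4$. Engel and Schreieder \cite{ES} found obstructions at odd primes in higher dimensions. Since non-algebraicity may be lost under specialization, these theorems do not apply to the non-simple varieties considered here. We use neither these theorems nor the matroids on which their proofs are based.
\item[(ii)] Let $g=2$. By the K\"unneth formula, the integral Hodge classes in $H^4(X\times X',\Z)$ are generated by the two factors and the product of the two polarizations. So they are all algebraic, and the failure in Theorem \ref{main} is created by an isogeny.
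\end{itemize}
\end{rems}

Now let us turn to the role of the polarizations. The next result holds for all primes and needs no genericity assumption.

\begin{thm}
\label{positive}
Let $p$ be a prime and $Q$ an arbitrary complex abelian variety. Let $A,B\subset Q$ be abelian subvarieties of codimension $2$ such that $[A]\equiv[B]\bmod p$. Suppose that there is a class $b\in H^2(Q/B,\Z)$ with the following properties.
\begin{itemize}
\item[(i)] The integer $b^2/2$ is not divisible by $p$.
\item[(ii)] The pullback of $b$ to $Q$ is congruent modulo $p$ to a divisor class.
\end{itemize}
(E.g., $b$ is a polarization of degree prime to $p$.) Then $([B]-[A])/p$ is algebraic.
\end{thm}

Combining the two theorems, we get the following dichotomy.

\begin{cor}
Let $g=n=2$ and let $(J,J')\in\DD^2$ be very general. Then $([B]-[A])/2$ is algebraic if and only if $d$ is odd.
\end{cor}

\begin{rem}
Our obstruction has order $2$. We do not know the answer to ({\bf Q2}) when $p$ is odd and there is no class $b$ as in Theorem \ref{positive}.
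\end{rem}

\begin{rem}
\label{method}
Let us describe the proof of Theorem \ref{main} for $g=2$. We exhibit an integer combination of eight real $3$-tori in $Q$ that bounds a $4$-chain, whose intersection number with $B-A$ is $n/2$ modulo $n$. Each of these tori vanishes in some totally toric degeneration of $Q$. A weight argument then shows that they may be placed so that the chain has intersection number $0$ with any given homologically trivial algebraic cycle. This is impossible for a cycle of the form $nZ-(B-A)$.

The idea of testing cycles of codimension $2$ against classes of degree $3$ on a degenerate fiber goes back to Bloch and Esnault \cite{BE}; see also Totaro \cite{Totaro} and, for toric degenerations, Scavia \cite{Scavia}. Diaz \cite{Diaz} applied it to the integral Hodge conjecture for quotient varieties. Proposition \ref{rigid} is a vanishing theorem in the spirit of Green \cite{Green} and Nori \cite{Nori}; we prove it with holomorphic $2$-forms, as in Mumford \cite{Mumford}. Lemma \ref{half} amounts to the computation of a differential character in the sense of Cheeger and Simons \cite{CS}. Theorem \ref{positive} rests on de Jong's period-index theorem \cite{deJong} and on a Chern class computation of the kind used by Kresch \cite{Kresch}.
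\end{rem}

Here is the plan of the paper. Section \ref{tori} is purely topological and contains the relation between the eight tori. In Section \ref{weights} we integrate monodromy invariant classes over vanishing tori. In Section \ref{families} we attach such a class to every homologically trivial cycle on the family of fourfolds $Q$. Theorem \ref{main} is proven in Section \ref{mainproof}, and Theorem \ref{positive} in Section \ref{positiveproof}.

\section{Real subtori and their linking numbers}
\label{tori}

All chains in this section are smooth singular chains with integer coefficients. We identify cohomology classes on a real torus with translation invariant forms.

Let $\Pi$ be a lattice and $w_1,w_2,w_3\in\Pi$. We write $\langle w_1,w_2,w_3\rangle$ for the image of a fixed fundamental cycle of $(\R/\Z)^3$ under the homomorphism
$$(\R/\Z)^3\to(\Pi\otimes\R)/\Pi,\qquad (t_1,t_2,t_3)\mapsto t_1w_1+t_2w_2+t_3w_3.$$
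We call such a cycle $\tau$ {\sl linear}. Its homology class is $w_1\wedge w_2\wedge w_3$. Let us put $\epsilon(\tau)=1$ if $w_1,w_2,w_3$ are linearly independent in $\Pi/2\Pi$, and $\epsilon(\tau)=0$ otherwise.

\begin{lem}
\label{half}
Let $\Sigma$ be a $4$-chain in $\R^4/\Z^4$ with $\partial\Sigma=\sum_j c_j\tau_j$, where the $\tau_j$ are linear cycles and $c_j\in\Z$. Then
$$\int_\Sigma\vol\equiv\frac12\sum_j c_j\,\epsilon(\tau_j) \bmod \Z.$$
\end{lem}

\begin{proof}
If $\tau_j=\langle w_1,w_2,w_3\rangle$, let us write
$$\det(\,\cdot\,,w_1,w_2,w_3)=k_j\xi_j,$$
where $k_j\ge0$ is an integer and $\xi_j$ is a primitive linear form on $\Z^4$. Then $k_j\equiv\epsilon(\tau_j)\bmod 2$. As a current, $\tau_j$ is $k_j$ times the subtorus $H_j=\{\xi_j\equiv0 \bmod \Z\}$, cooriented by $\xi_j$. Since $\sum c_j\tau_j$ is homologous to zero,
\begin{equation}
\label{sumxi}
\sum_j c_jk_j\xi_j=0.
\end{equation}

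The current of integration over $\Sigma$ is an integrable function $h$ with integer values, namely the multiplicity with which $\Sigma$ covers a point. Let $\delta_j$ be the pullback under $\xi_j$ of the Dirac $1$-form at $0\in\R/\Z$. By the Stokes formula, $dh=-\sum c_jk_j\delta_j$.

On the other hand, the fractional part $\{\xi_j\}$ satisfies $d\{\xi_j\}=d\xi_j-\delta_j$. In light of \eqref{sumxi}, the function $\sum c_jk_j\{\xi_j\}$ has integer values and has the same differential as $h$. So it differs from $h$ by an integer constant almost everywhere. It remains to notice that the mean value of each $\{\xi_j\}$ is $1/2$.
\end{proof}

In the rest of this section $g=2$, the integers $d$ and $n$ are even, and $Q,A,B$ are as in \eqref{gamma}. The complex structure plays no role here. Let us put
$$Q^\circ=Q\setminus(A\cup B).$$
We write elements of $\Lambda$ in the form
$$(u,u')=(x+ny,x),\qquad x,y\in\Z^4,$$
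so that $x_1,\dots,x_4,y_1,\dots,y_4$ are integral coordinates on $\Lambda$. For a subset $I\subset\{1,2,3,4\}$ let $\pi_I:Q\to\R^4/\Z^4$ be the homomorphism whose $i$th coordinate is $y_i$ if $i\in I$ and $x_i$ if $i\notin I$. Expanding $f^*\vol$, we get
\begin{equation}
\label{expand}
\gamma=\sum_{I\ne\emptyset}n^{|I|-1}\pi_I^*\vol .
\end{equation}

\begin{defn}
\label{isotropic}
A pair of vectors $v,w\in\Z^4$ is called {\sl isotropic} if it is part of a basis of $\Z^4$ and $\psi(v,w)=0$. For such a pair we put, in the coordinates $(u,u')$,
$$\tau(v,w)=\big\langle (v,v),\,(w,w),\,(nv,0)\big\rangle .$$
We write $\phi(v,w)$ for the number of indices $i$ such that the $i$th coordinate of $v$ is odd and $e_i$ does not lie in the span of $v$ and $w$ modulo $2$.
\end{defn}

\begin{rems}
\label{tauprop}
\begin{itemize}
\item[(i)] In the coordinates $(x,y)$ the three vectors are $(v,0)$, $(w,0)$ and $(0,v)$. Hence $\tau(v,w)$ is the fundamental cycle of an embedded subtorus, and its homology class is
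$$(v\wedge w)\otimes v\in(\wedge^2\Z^4)\otimes\Z^4\subset\wedge^3\Lambda .$$
The same description shows that
$$\sum_{i=1}^4\epsilon\big(\pi_{\{i\}}\tau(v,w)\big)=\phi(v,w).$$
\item[(ii)] The plane $L=\Q v+\Q w$ is Lagrangian for $\psi$, and in the coordinates $(u,u')$ the three vectors lie in $L\oplus L$. In particular, $f$ and $f'$ map $\tau(v,w)$ into subtori of dimension $2$.
\item[(iii)] By (ii), the points $a\in Q$ for which $\tau(v,w)+a$ meets $A\cup B$ form a union of two closed subgroups of real codimension $2$. The complement of this union is connected. Therefore all translates of $\tau(v,w)$ that lie in $Q^\circ$ define the same class
$$[\tau(v,w)]^\circ\in H_3(Q^\circ,\Z).$$
\end{itemize}
\end{rems}

Let us consider the following isotropic pairs $(v_j,w_j)$ and integers $c_j$.
$$
\begin{array}{c|l|l|c|c}
j & v_j & w_j & c_j & \phi(v_j,w_j)\\ \hline
1 & e_1+2e_3 & e_2-(d/2)e_4 & 1 & 0\\
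2 & e_1+e_3+e_4 & e_2-de_4 & 1 & 3\\
3 & e_1+e_3 & e_2-de_4 & -1 & 2\\
4 & e_1+2e_3+e_4 & e_2-(d/2)e_4 & -1 & 2\\
5 & e_4 & e_1 & -d/2 & 0\\
6 & e_3+e_4 & e_2 & 1 & 2\\
7 & e_3 & e_2 & -1 & 0\\
8 & e_4 & e_2 & -1 & 0
\end{array}
$$
We put $\tau_j=\tau(v_j,w_j)$. For $\sigma\in H_4(Q,Q^\circ;\Z)$ we write $\sigma\cdot A$ and $\sigma\cdot B$ for the intersection numbers, i.e., for the values on $\sigma$ of the classes of $A$ and $B$ in $H^4(Q,Q^\circ;\Z)$.

\begin{prop}
\label{linking}
\begin{itemize}
\item[(i)] The cycle $\sum_{j=1}^8c_j\tau_j$ is homologous to zero in $Q$.
\item[(ii)] If $\sigma\in H_4(Q,Q^\circ;\Z)$ satisfies $\partial\sigma=\sum_{j=1}^8 c_j[\tau_j]^\circ$, then
$$\sigma\cdot B-\sigma\cdot A\equiv n/2 \bmod n.$$
\end{itemize}
\end{prop}

\begin{proof}
Let us put $\ell_j=v_j\wedge w_j$. It follows from the table that
$$\ell_4-\ell_1=\ell_2-\ell_3=\ell_6-\ell_7=\ell_8,\qquad \ell_2-\ell_4=(d/2)\ell_5-\ell_7.$$
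In the tensor $\sum c_j\ell_j\otimes v_j$ the vector $e_2$ does not occur in the second factor. The coefficients of $e_1$, $e_3$ and $e_4$ are, respectively,
\begin{gather*}
\ell_1+\ell_2-\ell_3-\ell_4=0,\\
2\ell_1+\ell_2-\ell_3-2\ell_4+\ell_6-\ell_7=0,\\
\ell_2-\ell_4-(d/2)\ell_5+\ell_6-\ell_8=0.
\end{gather*}
This gives us (i).

Let us choose a $4$-chain $\Sigma$ with $\partial\Sigma=\sum c_j\tau_j$ and apply Lemma \ref{half} to the chains $\pi_I\Sigma$. Since $n$ is even, the terms of \eqref{expand} with $|I|\ge2$ have integral periods on $\Sigma$. By Remark \ref{tauprop}(i),
\begin{equation}
\label{onehalf}
\int_\Sigma\gamma\equiv\frac12\sum_j c_j\,\phi(v_j,w_j)=\frac{3-2-2+2}{2}=\frac12 \bmod\Z .
\end{equation}

Let us translate each $\tau_j$ into $Q^\circ$ and add to $\Sigma$ the cylinders swept out by these translations, with multiplicities $c_j$. We get a chain $\Sigma_0$ whose class $\sigma_0\in H_4(Q,Q^\circ;\Z)$ has boundary $\sum c_j[\tau_j]^\circ$. By Remark \ref{tauprop}(ii), the maps $f$ and $f'$ have rank at most $3$ on the cylinders. Hence $\int_{\Sigma_0}\gamma=\int_\Sigma\gamma$.

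By the same remark, $f(\partial\Sigma_0)$ is zero as a current. So the multiplicity function of $f(\Sigma_0)$ is constant almost everywhere, and this constant is $\int_{\Sigma_0}f^*\vol$. Near the origin of $X$ the multiplicity equals $\sigma_0\cdot B$. The same argument applies to $f'$ and $A$. It follows from \eqref{onehalf} that
$$\sigma_0\cdot B-\sigma_0\cdot A=n\int_{\Sigma_0}\gamma\equiv n/2\bmod n.$$
Finally, $\sigma-\sigma_0$ comes from $H_4(Q,\Z)$, on which $[B]-[A]=n\gamma$ takes values in $n\Z$.
\end{proof}

\section{Toric degenerations and weights}
\label{weights}

In this section cohomology has rational coefficients and carries Deligne's mixed Hodge structure \cite{Deligne}; we write $W_\bullet$ for the weight filtration. Morphisms of mixed Hodge structures are strict with respect to $W_\bullet$. If $V_0$ is a smooth divisor in a smooth variety $\mathcal V$, then the residue map
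$$\Res:H^k(\mathcal V\setminus V_0)\to H^{k-1}(V_0)$$
sends $W_i$ to $W_{i-2}$. Up to sign, the integral of $\Res(\alpha)$ over a cycle in $V_0$ is the integral of $\alpha$ over the tube around this cycle.

\begin{lem}
\label{corner}
Let $V$ be a nonempty Zariski open subset of $\Gm^k$ and $\alpha\in W_{2k-1}H^k(V)$. Then there are $r_1,\dots,r_k>0$ such that the torus
$$\{|z_1|=r_1,\dots,|z_k|=r_k\}$$
lies in $V$ and the integral of $\alpha$ over it is zero.
\end{lem}

\begin{proof}
We use induction on $k$. If $k=0$ then $\alpha\in W_{-1}H^0(V)=0$. Let $k>0$, and let $\mathcal V$ be the complement in $\Gm^{k-1}\times\mathbb A^1$ of the closure of $\Gm^k\setminus V$. For dimension reasons, $V_0=\mathcal V\cap\{z_k=0\}$ is a nonempty open subset of $\Gm^{k-1}$. We have $\mathcal V\setminus V_0=V$ and
$$\Res(\alpha)\in W_{2k-3}H^{k-1}(V_0).$$
The induction hypothesis provides a torus in $V_0$ for $\Res(\alpha)$. Its product with a sufficiently small circle $\{|z_k|=r_k\}$ has the required properties.
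\end{proof}

Let $C$ be a smooth connected affine curve, $c_0\notin C$ a point of its smooth completion, and $\mathcal Y\to C$ an abelian scheme of relative dimension $r$. Let $\mathcal G\to C\cup\{c_0\}$ be the identity component of its N\'eron model. Suppose that $\mathcal Y$ has {\sl toric reduction} at $c_0$, i.e., the fiber $G_0$ of $\mathcal G$ over $c_0$ is an algebraic torus. This property is preserved by isogenies and by finite base change \cite[Sects. 7.3 and 7.4]{BLR}.

The exponential map $\mathrm{Lie}(\mathcal G)\to\mathcal G$ is a local biholomorphism. Hence a basis of its kernel over $c_0$ extends to sections of the kernel over a small disc $\Delta$ around $c_0$, and these sections form a frame of $\mathrm{Lie}(\mathcal G)$. Dividing by the lattice that they generate, we get a holomorphic homomorphism over $\Delta$
$$\Phi:G_0\times\Delta\to\mathcal G,$$
which is a local biholomorphism and is the identity on $G_0$. For $c\in\Delta\setminus\{c_0\}$ it embeds $H_1(G_0,\Q)$ into $H_1(Y_c,\Q)$. We call the image the {\sl vanishing subspace}. It has dimension $r$ and is fixed by the monodromy around $c_0$.

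\begin{prop}
\label{vanishing}
Let $\mathcal U\subset\mathcal Y$ be a nonempty Zariski open subset that is a topological fiber bundle over $C$, with fibers $U_c$. Let $\eta$ be a global section of the local system $H^3(U_c)$ on $C$, whose values lie in $W_4H^3(U_c)$. Let $P$ be a $3$-dimensional subspace of the vanishing subspace.

Then, for all $c$ sufficiently close to $c_0$, the real subtorus of $Y_c$ with first homology $P$ has a translate that lies in $U_c$ and on which $\eta_c$ has integral zero.
\end{prop}

\begin{proof}
Since $C$ is an affine curve, the Leray spectral sequence shows that $\eta$ comes from a class $\tilde\eta\in H^3(\mathcal U)$. By the strictness of the restriction to a fiber, we may choose $\tilde\eta\in W_4H^3(\mathcal U)$. Shrinking $C$, we may assume that there is an invertible regular function $t$ on $C$ with a simple zero at $c_0$.

Let $\mathcal V$ be the complement in $\mathcal G$ of the closure of $\mathcal Y\setminus\mathcal U$. Then $V_0=\mathcal V\cap G_0$ is a nonempty open subset of $G_0$, and $\mathcal V\setminus V_0=\mathcal U$. The class of $dt/(2\pi i t)$ lies in $W_2H^1(\mathcal U)$, so
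$$\eta_0:=\Res\Big(\frac{dt}{2\pi i\,t}\cup\tilde\eta\Big)\in W_4H^3(V_0).$$
If $z$ is a $3$-cycle in $V_0$ and $\rho>0$ is small, then $\Phi(z\times\{|t|=\rho\})$ lies in $\mathcal U$ and is the tube around $z$. Therefore
\begin{equation}
\label{special}
\int_{\Phi(z\times\{c\})}\eta_c=\pm\int_z\eta_0
\end{equation}
for all $c$ close to $c_0$.

Let $H\cong\Gm^3$ be the algebraic subtorus of $G_0$ that corresponds to $P$. Let us choose a coset of $H$ that meets $V_0$, and apply Lemma \ref{corner} with $k=3$ to the restriction of $\eta_0$ to the intersection. We obtain a translate $z\subset V_0$ of the maximal compact subgroup of $H$ with $\int_z\eta_0=0$. Since $\Phi$ is a homomorphism on each fiber, $\Phi(z\times\{c\})$ covers a translate of the subtorus with first homology $P$. Now \eqref{special} gives the assertion.
\end{proof}

\section{Cycles on families of pairs of abelian surfaces}
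\label{families}

Cohomology still has rational coefficients. Let $M$ be the connected fine moduli space of principally polarized abelian surfaces with a level $N$ structure, where $N\ge3$.

If $\pi:\mathcal Y\to S$ is an abelian scheme, then multiplication by $2$ acts on $R^j\pi_*\Q$ as $2^j$. So the Leray spectral sequence degenerates, and $H^i(S,R^j\pi_*\Q)$ is identified with the eigenspace of $[2]^*$ in $H^{i+j}(\mathcal Y)$ for the eigenvalue $2^j$. These eigenspaces are direct summands as mixed Hodge structures.

\begin{lem}
\label{noforms}
Let $S'\to M$ be an \'etale morphism of varieties and $\mathcal X'\to S'$ the pullback of the universal surface. Let $E\subset H^2(\mathcal X')$ be the eigenspace of $[2]^*$ for the eigenvalue $2$. Then the Hodge filtration of $E$ satisfies $F^2E_\C=0$.
\end{lem}

\begin{proof}
The space $F^2H^2(\mathcal X',\C)$ is the space of holomorphic $2$-forms on $\mathcal X'$ with logarithmic poles at infinity \cite{Deligne}. So it suffices to show that a holomorphic $2$-form $\omega$ with $[2]^*\omega=2\omega$ is zero.

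Locally on $S'$, the entries $\Omega_{11},\Omega_{12},\Omega_{22}$ of the symmetric period matrix $\Omega$ are coordinates, and the fibers are $\C^2/(\Z^2+\Omega\Z^2)$. Let $z_1,z_2$ be the coordinates on $\C^2$. The form $\omega$ is homogeneous of degree one in $(z,dz)$, i.e.,
$$\omega=\sum_{i=1}^2(dz_i\wedge\alpha_i+z_i\beta_i),$$
where $\alpha_i$ and $\beta_i$ are holomorphic forms on the base. The invariance under translations by $\Z^2$ means that $\beta_1=\beta_2=0$. The invariance under translations by $\Omega\Z^2$ then means that
$$d\Omega_{11}\wedge\alpha_1+d\Omega_{12}\wedge\alpha_2=0,\qquad
d\Omega_{12}\wedge\alpha_1+d\Omega_{22}\wedge\alpha_2=0.$$
By the first equation, $\alpha_1$ and $\alpha_2$ do not involve $d\Omega_{22}$. By the second one, they do not involve $d\Omega_{11}$. So both are multiples of $d\Omega_{12}$, and now the two equations give $\alpha_1=\alpha_2=0$.
\end{proof}

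Let $S$ be a connected variety that is \'etale over $M\times M$. Let $\mathcal X$ and $\mathcal X'$ be the two universal surfaces over $S$, and let $\pi:\mathcal Q\to S$ be an abelian scheme that is isogenous to $\mathcal X\times_S\mathcal X'$. We write $R^j=R^j\pi_*\Q$. Then $R^1=\mathbb V\oplus\mathbb V'$, where $\mathbb V$ and $\mathbb V'$ are the local systems of first cohomology of the two surfaces. If $\theta$ and $\theta'$ are the classes of their polarizations, then
$$\wedge^2\mathbb V=\Q\theta\oplus\mathbb T,\qquad \wedge^2\mathbb V'=\Q\theta'\oplus\mathbb T',$$
where $\mathbb T$ and $\mathbb T'$ are the primitive parts. Since $\wedge^3\mathbb V=\theta\mathbb V$ and $\wedge^3\mathbb V'=\theta'\mathbb V'$, we have
\begin{equation}
\label{Rthree}
R^3=\theta R^1\oplus\theta'R^1\oplus(\mathbb T\otimes\mathbb V')\oplus(\mathbb V\otimes\mathbb T'),
\end{equation}
and each of the first two summands is isomorphic to $R^1$.

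\begin{prop}
\label{rigid}
Let $\mathcal W$ be an algebraic cycle of codimension $2$ on $\mathcal Q$. Then the component of $[\mathcal W]$ in $H^1(S,R^3)$ lies in $H^1(S,\theta R^1\oplus\theta'R^1)$.
\end{prop}

\begin{proof}
Pulling back by an isogeny, we may assume that $\mathcal Q=\mathcal X\times_S\mathcal X'$. By \eqref{Rthree} and symmetry, it is enough to prove that the component
$$\nu\in H^1(S,\mathbb T\otimes\mathbb V')$$
of $[\mathcal W]$ vanishes.

Restriction to a dense Zariski open subset is injective on $H^1$. So we may assume that the first projection $S\to M$ factors as $S\to S_1\to M$, where $S_1\to M$ is \'etale and $S\to S_1$ is a topological fiber bundle with connected fibers \cite[Cor. 5.1]{Verdier}. Let $S'$ be a fiber over a point whose abelian surface $X$ has Picard number one. Then $S'$ is \'etale over the second factor $M$. Hence the image of $\pi_1(S')$ has finite index in $\pi_1(M)$ and
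$$H^0(S',\mathbb T\otimes\mathbb V')=0.$$
By the Leray spectral sequence of $S\to S_1$, the restriction map
$$H^1(S,\mathbb T\otimes\mathbb V')\to H^1(S',\mathbb T\otimes\mathbb V')=T\otimes E$$
is injective. Here $T$ is the primitive part of $H^2(X)$, and $E=H^1(S',\mathbb V')$ is as in Lemma \ref{noforms}.

The image of $\nu$ in $T\otimes E$ is a component of the class of an algebraic cycle on $X\times\mathcal X'_{S'}$. By Poincar\'e duality on $X$, it is a morphism of mixed Hodge structures $T\to E$. According to Lemma \ref{noforms}, this morphism kills $H^{2,0}(X)$. Since $X$ has Picard number one, the Hodge structure $T$ is simple. Therefore the morphism is zero, and $\nu=0$.
\end{proof}

\begin{cor}
\label{invariant}
Let $\mathcal W$ be a cycle of codimension $2$ on $\mathcal Q$, whose components are flat over $S$ and whose fibers $W_s$ are homologous to zero. Let $\Theta$ and $\Theta'$ be relative divisors on $\mathcal Q$, whose classes on the fibers are nonzero multiples of $\theta$ and $\theta'$. Let $\mathcal U\subset\mathcal Q$ be a Zariski open subset that is disjoint from the supports of $\mathcal W$, $\Theta$ and $\Theta'$. Suppose that the pair $(\mathcal Q,\mathcal U)$ is topologically locally trivial over $S$.

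Then the local system $H^3(U_s)$ has a global section $\eta$ such that for all $s\in S$:
\begin{itemize}
\item[(i)] the coboundary of $\eta_s$ is the class $[W_s]\in H^4(Q_s,U_s)$;
\item[(ii)] $\eta_s\in W_4H^3(U_s)$.
\end{itemize}
\end{cor}

\begin{proof}
Let us choose a finite bouquet of circles $K$ and a map $K\to S$ that sends the vertex to $s$ and is surjective on fundamental groups. We write $(\mathcal Q_K,\mathcal U_K)$ for the pullback of $(\mathcal Q,\mathcal U)$. The kernel of the restriction $H^j(\mathcal Q_K)\to H^j(Q_s)$ is $H^1(K,R^{j-1})$, and this identification is compatible with multiplication by classes on $\mathcal Q_K$. It follows from Proposition \ref{rigid} that
$$[\mathcal W]=[\Theta]\cup\beta+[\Theta']\cup\beta'\quad\text{in } H^4(\mathcal Q_K),$$
where the classes $\beta,\beta'\in H^2(\mathcal Q_K)$ restrict to zero on $Q_s$.

Now let us view $[\mathcal W]$, $[\Theta]$ and $[\Theta']$ as classes relative to $\mathcal U_K$. Then
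$$[\mathcal W]-[\Theta]\cup\beta-[\Theta']\cup\beta'\in H^4(\mathcal Q_K,\mathcal U_K)$$
is the coboundary of a class in $H^3(\mathcal U_K)$. The restriction $\eta_s$ of this class to $U_s$ is invariant under $\pi_1(K)$, hence under $\pi_1(S)$, and its coboundary is $[W_s]$. So $\eta_s$ extends to a global section, which satisfies (i) at all points of $S$.

The class $[W_s]$ lies in $W_4H^4(Q_s,U_s)$. By strictness, it is the coboundary of some element of $W_4H^3(U_s)$. This element differs from $\eta_s$ by a class that comes from $H^3(Q_s)$, which is pure of weight $3$. This gives us (ii).
\end{proof}

\section{Abelian varieties glued along torsion of even level}
\label{mainproof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $m$ be an odd integer. By the theory of relative Hilbert schemes \cite[Sect. 3.3.1]{Voisin}, the locus in $\DD^2$ where $m\gamma$ is algebraic is a countable union of closed analytic subsets. So it suffices to prove, for each $m$, that none of these subsets is the whole of $\DD^2$. In Steps 1--4 we assume that $g=2$.

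{\bf Step 1}. The form $\psi$ is unimodular on the lattice $\Lambda_1$ with basis $e_1/d,e_2,e_3,e_4$. Let $\Gamma\subset\Sp(\Lambda_1)\cong\Sp_4(\Z)$ be the principal congruence subgroup of level $N=3nd$, and let $M=\Gamma\backslash\DD$. Since
$$N(\Lambda_1\oplus\Lambda_1)\subset\Lambda\subset\Lambda_1\oplus\Lambda_1,$$
the fourfolds $Q$ form an abelian scheme $\mathcal Q$ over $M\times M$, which is isogenous to the product of the universal surfaces. The surfaces $A$ and $B$ form abelian subschemes $\mathcal A$ and $\mathcal B$.

Suppose that $m\gamma$ is algebraic on all fibers. Using the Hilbert schemes again, we find a dense Zariski open subset $M^\circ\subset M\times M$, a connected finite \'etale cover $S\to M^\circ$, and a cycle $\mathcal Z$ on $\mathcal Q_S$ with flat components, whose fibers have class $m\gamma$. Then the fibers of
$$\mathcal W=n\mathcal Z-m(\mathcal B-\mathcal A)$$
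are homologous to zero.

Shrinking $M^\circ$, we may choose $\Theta$ and $\Theta'$ as in Corollary \ref{invariant}. Let $\mathcal U\subset\mathcal Q_S$ be the complement of the supports of $\mathcal Z$, $\mathcal A$, $\mathcal B$, $\Theta$ and $\Theta'$. Shrinking $M^\circ$ once more, we may assume that:
\begin{itemize}
\item the pair $(\mathcal Q_S,\mathcal U)$ is topologically locally trivial over $S$ \cite{Verdier};
\item $M^\circ$ is stable under the finite group $(\Sp(\Lambda_1)/\Gamma)^2$.
\end{itemize}
Let $\eta$ be the section provided by Corollary \ref{invariant}.

{\bf Step 2}. The preimage $\DD^\circ$ of $M^\circ$ in $\DD^2$ is connected. Let $\tilde S$ be a connected component of $S\times_{M^\circ}\DD^\circ$. It is a covering space of $\DD^\circ$. Over $\tilde S$ the family $(\mathcal Q,\mathcal A,\mathcal B)$, viewed as a family of real tori, is the constant family $(Q,A,B)$ of Section \ref{tori}.

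Let $L\subset\Q^4$ be any Lagrangian plane. We claim that there are
\begin{itemize}
\item a smooth connected affine curve $C$ with a morphism $C\to S$,
\item a point $c_0$ at infinity of $C$, at which $\mathcal Q_C$ has toric reduction,
\item a small radial segment in $C$ that tends to $c_0$, and a lift of it to $\tilde S$,
\end{itemize}
such that along this lift the vanishing subspace is $L\oplus L\subset\Lambda\otimes\Q$.

Indeed, let us consider the pair of families of curves of genus two
$$y^2=x^2(x^2-1)^2+t\,h(x),\qquad y^2=x^2(x^2-1)^2+t\,h'(x).$$
Here the sextic polynomials $h$ and $h'$ are chosen so that for $t=1$ both curves are smooth and the pair of their Jacobians, with any level structure, lies in $M^\circ$. This is possible because Jacobians are dense in $M$. For $t=0$ each curve consists of two projective lines that meet in three nodes. So both Jacobians have toric reduction at $t=0$. By the Picard--Lefschetz formula, the local monodromy of each of them is unipotent and its fixed subspace is a Lagrangian plane.

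Adding level structures and removing finitely many points, we get a curve $C_1\to M^\circ$ with a point of toric reduction at infinity. Let us lift a radial segment at this point to $\DD^\circ$. The group $\Sp(\Lambda_1)$ acts transitively on the Lagrangian planes in $\Q^4$. Hence, after composing $C_1\to M^\circ$ and the lift with an element of $\Sp(\Lambda_1)^2$, we may assume that the fixed subspace of the local monodromy is $L\oplus L$.

Now let us lift the segment further to $\tilde S$. This lift singles out a component $C$ of $C_1\times_{M^\circ}S$ and a point $c_0$ at infinity of $C$. The local monodromy is replaced by its power, which has the same fixed subspace $L\oplus L$. The vanishing subspace of $\mathcal Q_C$ lies in $L\oplus L$ and has dimension $4$. This proves the claim.

{\bf Step 3}. Let us fix a point of $\tilde S$. We write $Z$, $W$ and $U\subset Q^\circ$ for the fibers of $\mathcal Z$, $\mathcal W$ and $\mathcal U$ over it, and $\eta_*\in H^3(U,\Q)$ for the value of $\eta$.

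Let $\tau_j$ be one of the eight tori of Proposition \ref{linking}. By Remark \ref{tauprop}(ii), its first homology lies in $L\oplus L$ for a Lagrangian plane $L$. Let us apply Proposition \ref{vanishing} to the curve that Step 2 attaches to $L$. We obtain a point of $\tilde S$ over which some translate of $\tau_j$ lies in $\mathcal U$ and has period zero with respect to $\eta$. Let us transport the homology class of this translate to our fixed point along a path in $\tilde S$. Since $\eta$ is flat and the family $Q^\circ$ is constant over $\tilde S$, we get a class $t_j\in H_3(U,\Z)$ with the following properties:
\begin{equation}
\label{tj}
\langle\eta_*,t_j\rangle=0,\qquad t_j\mapsto[\tau_j]^\circ\in H_3(Q^\circ,\Z).
\end{equation}
(The second property uses Remark \ref{tauprop}(iii).)

{\bf Step 4}. By Proposition \ref{linking}(i), the class $\sum c_jt_j$ maps to zero in $H_3(Q,\Z)$. So it is the boundary of some $\sigma\in H_4(Q,U;\Z)$. It follows from Corollary \ref{invariant}(i) and \eqref{tj} that
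$$n(\sigma\cdot Z)-m(\sigma\cdot B-\sigma\cdot A)=\sigma\cdot W=\pm\sum_j c_j\langle\eta_*,t_j\rangle=0.$$
Here $\sigma\cdot Z$ is an integer. On the other hand, Proposition \ref{linking}(ii), applied to the image of $\sigma$ in $H_4(Q,Q^\circ;\Z)$, tells us that
$$m(\sigma\cdot B-\sigma\cdot A)\equiv mn/2\not\equiv0\bmod n,$$
because $m$ is odd. This contradiction proves the theorem for $g=2$.

{\bf Step 5}. Let $g>2$. It is enough to find one point of $\DD^2$ at which $m\gamma$ is not algebraic. Let us split $\Z^{2g}=\Z^4\oplus\Z^{2g-4}$ and take
$$J=J_1\oplus J_0,\qquad J'=J_1'\oplus J_0.$$
Here $(J_1,J_1')$ defines a fourfold $Q_1$ on which the corresponding class $m\gamma_1$ is not algebraic, and $J_0$ defines an arbitrary principally polarized abelian variety $Y$ of dimension $g-2$.

Then $Q=Q_1\times Q_0$, where $Q_0$ is glued from two copies of $Y$. The diagonal $u\mapsto(u,u)$ induces a homomorphism of abelian varieties $Y\to Q_0$, which is a section of both projections $Q_0\to Y$. Therefore the pullback of $\gamma$ to $Q_1\times Y$ is $\gamma_1\times[\mathrm{point}]$, and the pushforward of this class to $Q_1$ is $\gamma_1$. Both operations preserve algebraic classes, so $m\gamma$ is not algebraic.
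\end{proof}

\section{Projective bundles on the quotient surfaces}
\label{positiveproof}

Let $p$ be a prime, and let $P$ be an \'etale locally trivial $\mathbb P^{p-1}$-bundle on a smooth projective variety $X$. We write $w(P)\in H^2(X,\F_p)$ for the obstruction to lifting its structure group from $\PGL_p$ to $\mathrm{SL}_p$, normalized so that
$$w(\mathbb P(\mathcal E))\equiv c_1(\mathcal E) \bmod p$$
for vector bundles $\mathcal E$ of rank $p$. The Kummer sequence maps $H^2(X,\F_p)$ onto the $p$-torsion of the Brauer group, and the kernel consists of the reductions of divisor classes. The bundle $P$ is the projectivization of an algebraic vector bundle if and only if $w(P)$ lies in this kernel.

We need the following well known consequence of de Jong's theorem \cite{deJong}, which asserts that period and index coincide for Brauer classes over the function field of a complex surface.

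\begin{lem}
\label{bundle}
If $X$ is a smooth projective surface, then every element of $H^2(X,\F_p)$ is of the form $w(P)$.
\end{lem}

\begin{proof}
Let $\alpha$ be the Brauer class of the given element. By de Jong's theorem, there is an $\alpha$-twisted coherent sheaf of rank $p$ on $X$. Its double dual $\mathcal E$ is locally free, because $X$ is a smooth surface. So the given element differs from $w(\mathbb P(\mathcal E))$ by a divisor class.

Let $C\subset X$ be a smooth curve. By Tsen's theorem, $\alpha$ is trivial on $C$, and therefore $\mathcal E|_C$ has a locally free twisted quotient $\mathcal L$ of rank one. The kernel of $\mathcal E\to\mathcal L$ is locally free with determinant $\det(\mathcal E)(-C)$. Passing to this kernel changes $w$ by $-[C]$. Since every divisor class is congruent modulo $p$ to the class of a smooth very ample curve, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{positive}]
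Let us consider the quotient maps
$$f:Q\to X:=Q/B,\qquad f':Q\to X':=Q/A,$$
and put $\gamma=([B]-[A])/p$. The reduction of $[B]$ modulo $p$ is a nonzero decomposable element of $\wedge^4H^1(Q,\F_p)$, and the corresponding $4$-dimensional subspace is $f^*H^1(X,\F_p)$. The same is true for $A$ and $X'$. Hence the congruence $[A]\equiv[B]$ yields a ring isomorphism
$$H^*(X,\F_p)\cong H^*(X',\F_p)$$
that is compatible with the pullbacks to $Q$ and preserves the class of a point. Let $b'\in H^2(X',\Z)$ be a class that corresponds to $b$ modulo $p$. The integers $\beta=b^2/2$ and $\beta'=b'^2/2$ are the Pfaffians of $b$ and $b'$, so
$$\beta'\equiv\beta\not\equiv0\bmod p.$$
By our assumption, there is a divisor class $D$ on $Q$ with
$$D\equiv f^*b\equiv f'^*b'\bmod p.$$

Lemma \ref{bundle} gives us a bundle $P$ on $X$ with $w(P)\equiv b$. Since $w(P)$ lifts to the integral class $b$, the bundle $P$ is topologically the projectivization of a topological vector bundle $\mathcal E$ of rank $p$ with $c_1(\mathcal E)=b$. Let $k\in\Z$ be the degree of $c_2(\mathcal E)$.

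Since $w(f^*P)\equiv D$, we have $f^*P=\mathbb P(\mathcal F)$ for an {\sl algebraic} vector bundle $\mathcal F$ on $Q$ with $c_1(\mathcal F)\equiv D\bmod p$. By the Lefschetz $(1,1)$-theorem, we may twist $\mathcal F$ by a line bundle so that $c_1(\mathcal F)=D$. The bundles $\End(\mathcal F)$ and $f^*\End(\mathcal E)$ are topologically isomorphic. Comparing their second Chern classes, we get
$$2p\,c_2(\mathcal F)-(p-1)D^2=\big(2pk-2(p-1)\beta\big)[B].$$
In the same way, $b'$ gives rise to an integer $k'$ and an algebraic vector bundle $\mathcal F'$ on $Q$ with
$$2p\,c_2(\mathcal F')-(p-1)D^2=\big(2pk'-2(p-1)\beta'\big)[A].$$
Let us subtract the second equality from the first one and divide by $2p$, which is legitimate because $H^4(Q,\Z)$ is torsion-free. We obtain
$$(p-1)\beta\,\gamma=c_2(\mathcal F')-c_2(\mathcal F)+k[B]-\Big(k'+(p-1)\frac{\beta-\beta'}{p}\Big)[A].$$
So $(p-1)\beta\gamma$ is algebraic. The class $p\gamma=[B]-[A]$ is algebraic as well. Since the integers $(p-1)\beta$ and $p$ are relatively prime, $\gamma$ is algebraic.
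\end{proof}

\end{document}
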